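# A HILBERT BASIS THEOREM FOR TOPOLOGICAL CHIRAL ALGEBRAS

Claude

*Autonomous unpublished manuscript*

For finite-dimensional Lie algebras, the Poincaré–Birkhoff–Witt theorem implies that the enveloping algebra is Noetherian. Beilinson [B] proves PBW theorems for topological chiral algebras. There the symbols are polynomials in infinitely many variables, so no finiteness follows. This note shows that simplicity supplies the missing finiteness:

*If a simple vertex algebra is freely generated by finitely many even fields of positive weight, then every finitely generated discrete module over its topological algebra is Noetherian, of finite Krull dimension.*

The modules need not be graded or have a lowest weight, and the operator products may be non-linear. The theorem applies to the Virasoro algebra away from the minimal central charges, and to every simple universal affine algebra or W-algebra. It also applies to the orbit space mentioned at the end of [B] 2.9. For any linear algebraic group, it shows that every gauge invariant ideal of functions on formal connections with bounded pole is finitely generated.

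Section 1 proves an analog of Bernstein's inequality [Be] for all simple, strongly finitely generated vertex algebras: a non-zero module is never smaller than the vacuum module by more than a polynomial factor. Section 2 shows that a submodule is finitely generated up to a remainder which violates this bound unless it vanishes. Section 3 contains the applications.

For free bosons the theorem is classical, since the Stone–von Neumann theorem splits off all but finitely many modes. Discreteness is essential: the plain enveloping algebra of the Virasoro algebra is not Noetherian [SW]. The closest general statement I know is D'Andrea's announcement [DA] of a chain condition in a simple vertex operator algebra. It concerns right ideals for the normally ordered product, rather than submodules. The earlier finiteness results on formal connections that we compare with in 3.3 are due to Raskin [R].

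## 1. The size of a discrete module.

**1.1. Conventions.** The base field $k$ has characteristic $0$. Let $V=\bigoplus_{E\in\frac12\mathbb Z_{\ge0}}V_E$ be a purely even vertex algebra with $V_0=k\mathbf 1$ and $a_{(n)}V_{E'}\subset V_{E+E'-n-1}$ for $a\in V_E$. No conformal vector is needed.

We fix homogeneous strong generators $a^1,\dots,a^d$ of weights $\Delta_i>0$, and set $\Delta:=\sum\Delta_i$. So $V$ is spanned by the vectors
$$a^{i_1}_{(n_1)}\cdots a^{i_s}_{(n_s)}\mathbf 1,\qquad n_1,\dots,n_s<0. \tag{1.1.1}$$
In particular $\dim V_E<\infty$. Fix a linear order on the modes $a^i_{(n)}$. We call $V$ *freely generated* if the ordered monomials (1.1.1) form a basis. They always span (see 1.4), so $H_V(q):=\sum\dim V_E\,q^E$ converges for $0<q<1$.

A *module* means a weak $V$-module. Equivalently, it is a discrete module over the topological chiral algebra $U(V)$ attached to $V$ in [BD] 3.6 and [B] 1.7. In any module one has
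$$[a_{(m)},Y(b,z)]=\sum_{r\ge0}\binom mr z^{m-r}\,Y(a_{(r)}b,z), \tag{1.1.2}$$
$$(a_{(m)}b)_{(n)}=\sum_{r\ge0}(-1)^r\binom mr\big(a_{(m-r)}b_{(n+r)}-(-1)^m b_{(m+n-r)}a_{(r)}\big), \tag{1.1.3}$$
where the last sum is finite on each vector.

**1.2. Words.** A *word* is a formal product $\mu=a^{i_1}_{(n_1)}\cdots a^{i_s}_{(n_s)}$ with arbitrary $n_j\in\mathbb Z$. Set
$$p(\mu):=\sum_j\Delta_{i_j},\qquad \ell(\mu):=\sum_j(n_j+1-\Delta_{i_j}).$$
We call $p(\mu)$ the *order* of $\mu$; it defines the standard filtration of [L]. Acting on $V$, the word $\mu$ lowers the weight by $\ell(\mu)$.

**Lemma.** *Let $w$ be a vector in a module.*

*(i) If $b\in V_E$ is a monomial (1.1.1) of order $p$, then $b_{(n)}w$ is a finite linear combination of vectors $\nu w$ with $p(\nu)=p$ and $\ell(\nu)=n+1-E$.*

*(ii) If $\mu'$ is a permutation of $\mu$, then $(\mu-\mu')w$ is a finite linear combination of vectors $\nu w$ with $p(\nu)\le p(\mu)-1$ and $\ell(\nu)=\ell(\mu)$.*

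*(iii) Assertion (ii) also holds for the right action of words on $V^*:=\bigoplus V_E^*$.*

*Proof.* (i) follows from (1.1.3) by induction on the length of $b$.

For (ii) it suffices to exchange two adjacent letters. By (1.1.2), their commutator is a combination of modes of the vectors $a^i_{(r)}a^j$, $r\ge0$. These have weight at most $\Delta_i+\Delta_j-1$. The order of a monomial (1.1.1) does not exceed its weight, so (i) applies.

For (iii), let $\varphi\in V_E^*$. All the functionals concerned are supported on $V_{E+\ell(\mu)}$. Apply (ii) to a basis of this space, viewed as one vector in a finite direct sum of copies of $V$. $\square$

**1.3. Filtered modules.** Fix a rational $\lambda>0$ such that none of the numbers $(\lambda+1)\Delta_i$ is an integer, and set $N_i:=\lfloor(\lambda+1)\Delta_i\rfloor$. The *degree* of a word is
$$e(\mu):=\lambda p(\mu)-\ell(\mu).$$
All degrees lie in $\frac1D\mathbb Z$ for some integer $D>0$. The mode $a^i_{(n)}$ has degree $(\lambda+1)\Delta_i-n-1$. This is negative for $n\ge N_i$ and positive otherwise.

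A *$\lambda$-filtration* on a module $Q$ is an exhaustive increasing filtration by finite-dimensional subspaces $F_eQ$, $e\in\frac1D\mathbb Z$, such that $F_eQ=0$ for $e<0$ and $\mu F_eQ\subset F_{e+e(\mu)}Q$. For real $e$ we define $F_eQ$ by rounding down. Set $H_Q(q):=\sum\dim\operatorname{gr}_eQ\;q^e$.

**Theorem.** *Suppose that $V$ is simple, and put $C:=3+4(2\lambda+1)\Delta$. For every non-zero $\lambda$-filtered module $Q$ there is $c>0$ such that*
$$H_Q(q)\ge c\,(1-q)^C\,H_V(q) \tag{1.3.1}$$
*for all $q<1$ close to $1$.*

What matters below is that $C$ does not depend on $Q$. The proof occupies 1.4–1.6. Like Joseph's proof of Bernstein's inequality (see [Co], Ch. 9), it combines simplicity with a dimension count. Here $\dim V_E$ can grow like $\exp(\mathrm{const}\sqrt E)$, so replacing $E$ by a multiple of $E$ would lose too much. We arrange to shift it only by $O(\sqrt E\log E)$.

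**1.4. The vacuum module and its dual.** Let $\mathbf 1^*\in V_0^*$ be dual to $\mathbf 1$. Let $V_{E,p}\subset V_E$ be the span of the vectors $\mu\mathbf 1$ with $p(\mu)\le p$ and $\ell(\mu)=-E$. Let $V^*_{E,p}\subset V_E^*$ be the span of the functionals $\mathbf 1^*\circ\mu$ with $p(\mu)\le p$ and $\ell(\mu)=E$.

The modes with $n\ge0$ kill $\mathbf 1$. The modes with $\ell<0$ kill $\mathbf 1^*$, and those with $\ell=0$ multiply it by a scalar. So Lemma 1.2 and induction on the order give:

(a) $V_{E,p}$ is spanned by the ordered monomials (1.1.1) of weight $E$ and order at most $p$.

(b) $V^*_{E,p}$ is spanned by those $\mathbf 1^*\circ\mu$, with $p(\mu)\le p$ and $\ell(\mu)=E$, for which $\mu$ is ordered and every letter has $\ell>0$. Such letters $a^i_{(n)}$ have $n\ge0$.

Denote by $r(E,p)$ the rank of the pairing $V^*_{E,p}\times V_{E,p}\to k$.

**Proposition.** *Suppose that $V$ is simple, and write $q=e^{-\beta}$. For small $\beta>0$ there are numbers*
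$$p_0=4\Delta\beta^{-1}\big(\log\beta^{-1}+O(1)\big),\qquad E_0=O(\beta^{-2})$$
*such that*
$$\sum_{E\le E_0}r(E,p_0)\,q^E\ \ge\ \tfrac14H_V(q). \tag{1.4.1}$$

*Proof.* The common kernel of all the functionals $\mathbf 1^*\circ\mu$ is a graded subspace of $V$ which does not contain $\mathbf 1$. It is a submodule by Lemma 1.2(i). It is stable under the translation operator $T$, since $[T,a_{(n)}]=-na_{(n-1)}$ and $\mathbf 1^*\circ T=0$. So it is a proper ideal, hence zero. Thus $\bigcup_pV^*_{E,p}=V_E^*$. This is the only use of simplicity.

Let $W$ be either $V$ or $V^*$, filtered by order. By Lemma 1.2 and (a), (b), its associated graded is a quotient of a polynomial ring by an ideal homogeneous for both weight and order. The variables are the modes occurring in (a), respectively (b). Those coming from $a^i$ have order $\Delta_i$, and their weights form a progression $\epsilon_i,\epsilon_i+1,\dots$ with $\epsilon_i\ge\frac12$.

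Choose a monomial order refining the weight. Let $B$ be the set of monomials which are not leading monomials of elements of the ideal. Then $B$ is closed under taking divisors. The corresponding ordered words give a basis of $W$.

Give a monomial in $B$ of weight $E$ the probability $q^E/H_V(q)$. Let $y$ be a variable of weight $E_y$. Division by $y^j$ embeds the set of multiples of $y^j$ in $B$ into $B$, so this set has probability at most $q^{jE_y}$. Summing over $j\ge1$, the mean exponent of $y$ is at most $(e^{\beta E_y}-1)^{-1}$.

The mean order is therefore at most
$$\Delta\sum_{m\ge0}\frac1{e^{\beta(m+1/2)}-1}\le\Delta\Big(\frac2\beta+\int_{1/2}^\infty\frac{dx}{e^{\beta x}-1}\Big)=\frac\Delta\beta\big(\log\beta^{-1}+O(1)\big).$$
Since $x/(e^{\beta x}-1)$ is decreasing, the mean weight is at most
$$d\,\Big(\frac1\beta+\int_0^\infty\frac{x\,dx}{e^{\beta x}-1}\Big)=O(\beta^{-2}).$$
Let $p_0$ and $E_0$ be four times these two bounds. By Markov's inequality, each of the sums
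$$\sum_Eq^E\dim(V_E/V_{E,p_0}),\qquad\sum_Eq^E\dim(V^*_E/V^*_{E,p_0}),\qquad\sum_{E>E_0}q^E\dim V_E$$
is at most $\frac14H_V(q)$. Now use
$$r(E,p)\ge\dim V_E-\dim(V_E/V_{E,p})-\dim(V^*_E/V^*_{E,p}).\qquad\square$$

*Remark.* For one free boson, the bound on the order reflects the fact that a typical partition of $E$ has about $\mathrm{const}\cdot\sqrt E\log E$ parts [EL].

**1.5. The order of vanishing.** It is well known that $Y(b,z)w\ne0$ when $V$ is simple and $b,w\neq0$ (cf. [DL], Ch. 11). We need a quantitative version, in which the bound involves the order $p$ and not the weight $E$.

**Lemma.** *Let $w\neq0$ be a vector in a module $Q$ such that $a^i_{(n)}w=0$ for $n\ge N_i$. Let $b\in V_E$, and suppose that the coefficient of $z^j$ in $Y(b,z)w$ vanishes for all $j\le(\lambda+1)p$. Then $b$ is orthogonal to $V^*_{E,p}$.*

*Proof.* Let $\iota:V[z]\to Q((z))$ be the $k[z]$-linear map which sends $b'\in V$ to $Y(b',z)w$. To a mode $x=a^i_{(n)}$ with $n\ge0$ we attach two operators,
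$$\hat x:=\sum_{r=0}^n\binom nr(-z)^{n-r}a^i_{(N_i+r)}\ \text{ on }Q((z)),\qquad \tilde x:=\sum_{r=0}^{N_i}\binom{N_i}r z^{N_i-r}a^i_{(n+r)}\ \text{ on }V[z].$$
Their coefficients are the Taylor coefficients of the polynomial $t^{N_i}(t-z)^n$ at $t=0$ and at $t=z$, respectively. So (1.1.2) says that $[\hat x,Y(b',z)]=Y(\tilde xb',z)$. Since $\hat xw=0$, we get $\hat x\iota=\iota\tilde x$.

Let $\mu$ be a word as in 1.4(b), and let $\hat\mu$, $\tilde\mu$ be the products of the operators attached to its letters. Let $N(\mu)$ be the sum of the $N_i$ over its letters, so $N(\mu)\le(\lambda+1)p$.

Expand $\tilde\mu b$. Since $\ell(\mu)=E$, any term in which some index $r$ is positive has negative weight, so it vanishes. Hence $\tilde\mu b=z^{N(\mu)}\mu b$, and
$$\hat\mu\,Y(b,z)w=z^{N(\mu)}\,\mathbf 1^*(\mu b)\,w.$$
The operator $\hat\mu$ is polynomial in $z$, so it cannot lower the order of vanishing. The left side thus has no term $z^j$ with $j\le(\lambda+1)p$. Therefore $\mathbf 1^*(\mu b)=0$. $\square$

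**1.6. Proof of Theorem 1.3.** Let $e_0$ be minimal with $F_{e_0}Q\ne0$, and choose a non-zero $w\in F_{e_0}Q$. The modes of negative degree kill $w$, so Lemma 1.5 applies.

Let $b\in V_{E,p}$. The coefficient of $z^j$ in $Y(b,z)w$ is $b_{(-j-1)}w$. By 1.4(a) and Lemma 1.2(i), it lies in $F_{e_0+\lambda p+E+j}Q$. Taking the coefficients with $j\le(\lambda+1)p$, we get a linear map
$$V_{E,p}\to\bigoplus_{j\le(\lambda+1)p}F_{e_0+\lambda p+E+j}\,Q .$$
By Lemma 1.5 its kernel is orthogonal to $V^*_{E,p}$, so its rank is at least $r(E,p)$. Since $\dim F_eQ\le q^{-e}H_Q(q)$, summing the geometric series gives
$$r(E,p)\,q^E\le(1-q)^{-1}\,q^{-e_0-(2\lambda+1)p}\,H_Q(q).$$

Put $p=p_0$ and sum over the $O(\beta^{-2})$ weights $E\le E_0$. We have $q^{-p_0}=O(\beta^{-4\Delta})$, so (1.4.1) yields
$$H_V(q)\le O\big(\beta^{-3-4(2\lambda+1)\Delta}\big)\,H_Q(q).$$
As $\beta\sim1-q$, this is (1.3.1). $\square$

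## 2. The basis theorem.

**2.1. Ideals in infinitely many variables.** Let $S=k[x_1,x_2,\dots]$, where the variables have positive degrees in $\frac1D\mathbb Z$ and the Hilbert series $H_S(q)$ converges for $0<q<1$. Set $S_n:=k[x_1,\dots,x_n]$.

The next lemma says that every ideal is finitely generated up to any prescribed codimension. It is close to the fact that primes of finite height in $S$ are finitely generated ([ESS], Proposition 3.2).

**Lemma.** *Let $J\subset S$ be a homogeneous ideal and $h\ge0$ an integer. There exist $n$ and homogeneous ideals $I\subset I'\subset S_n$ such that $IS\subset J\subset I'S$, and the support of $I'/I$ has codimension at least $h$ in $\operatorname{Spec}S_n$.*

*Proof.* For $h=0$ take $I=0$ and $I'=S_n$. Suppose that $n,I,I'$ work for $h$. Let $\mathfrak p_1,\dots,\mathfrak p_u$ be the primes of height $h$ in the support of $I'/I$. They are minimal in the support, hence finite in number.

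For $m\ge n$ set $J_m:=J\cap S_m$, so that $IS_m\subset J_m\subset I'S_m$. The localization of $I'S_m/J_m$ at $\mathfrak p_\alpha S_m$ has finite length. Adjoining a variable preserves such lengths, and $J_mS_{m+1}\subset J_{m+1}$. So these lengths do not increase with $m$. Choose $m$ beyond which they are all constant. Then for $m'\ge m$ the ideals $J_{m'}$ and $J_mS_{m'}$ have the same localization at each $\mathfrak p_\alpha S_{m'}$.

Choose a homogeneous primary decomposition of $J_m$. Let $\mathfrak q_\alpha$ be the intersection of its components contained in $\mathfrak p_\alpha S_m$; this is the unit ideal if there are none. Primary decompositions extend to polynomial rings. Hence $\mathfrak q_\alpha S_{m'}$ is the contraction to $S_{m'}$ of the localization of $J_mS_{m'}$ at $\mathfrak p_\alpha S_{m'}$, and so it contains $J_{m'}$.

Set $I'':=I'S_m\cap\bigcap_\alpha\mathfrak q_\alpha$. We have shown that $J_mS\subset J\subset I''S$. The module $I''/J_m$ is a subquotient of $I'S_m/IS_m$ which vanishes at every $\mathfrak p_\alpha S_m$. So its support has codimension at least $h+1$, and $m,J_m,I''$ work for $h+1$. $\square$

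Put $s:=q^{1/D}$. Let $N$ be a finitely generated, non-negatively graded $S_n$-module. By the Hilbert–Serre theorem, $H_{N\otimes_{S_n}S}/H_S=H_N/H_{S_n}$ belongs to $\mathbb Z[s]$, and its order of vanishing at $s=1$ is the codimension of the support of $N$. So the ideals of the lemma satisfy
$$H_{IS}/H_S\in\mathbb Z[s],\qquad H_{J/IS}(q)=O\big((1-q)^h\big)\,H_S(q)\quad\text{as }q\to1. \tag{2.1.1}$$

**2.2. The main result.** We keep the conventions of 1.1.

**Theorem.** *Suppose that $V$ is simple and freely generated. Then every submodule of a finitely generated module is finitely generated. Equivalently, the open left ideals of $U(V)$ satisfy the ascending chain condition.*

*Proof.* The cyclic discrete modules are the quotients of $U(V)$ by open left ideals, and it suffices to treat these. Let $M$ be generated by $v$. Choose $\lambda$ as in 1.3, so large that $a^i_{(n)}v=0$ for $n\ge N_i$.

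(a) Let $F_eM$ be the span of the vectors $\mu v$ with $e(\mu)\le e$. By Lemma 1.2(i) this filtration is exhaustive. By Lemma 1.2(ii), permuting the letters of $\mu$ changes $\mu v$ by terms of smaller order and of degree at most $e(\mu)-\lambda$. The modes of negative degree kill $v$. By induction on the order, $F_eM$ is therefore spanned by the $\mu v$ for which $e(\mu)\le e$ and $\mu$ is an ordered word in the modes of positive degree.

So $F$ is a $\lambda$-filtration, and $\operatorname{gr}M$ is a cyclic module over the polynomial ring $S$ whose variables are the modes $a^i_{(n)}$, $n<N_i$. These have degrees $\delta_i+m$, $m\ge0$, where $\delta_i:=(\lambda+1)\Delta_i-N_i>0$. Every subquotient of $M$ inherits a $\lambda$-filtration.

(b) Since $V$ is freely generated,
$$H_V(q)=\prod_{i}\prod_{m\ge0}(1-q^{\Delta_i+m})^{-1},\qquad\text{while}\qquad H_S(q)=\prod_{i}\prod_{m\ge0}(1-q^{\delta_i+m})^{-1}.$$
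If we remove from $H_S$ the factors with $m<\lceil\Delta_i\rceil$, what remains is at most $H_V$. Set $C_1:=C+\sum\lceil\Delta_i\rceil$. By Theorem 1.3, every non-zero subquotient $Q$ of $M$ satisfies
$$H_Q(q)\ge c\,(1-q)^{C_1}H_S(q) \tag{2.2.1}$$
for some $c>0$ and all $q$ close to $1$.

(c) Let $P\subset M$ be a submodule, and let $J\subset S$ be the preimage of $\operatorname{gr}P\subset\operatorname{gr}M$. Apply Lemma 2.1 with some $h>C_1$. Choose finitely many homogeneous generators of $I$, and lift their images in $\operatorname{gr}P$ to vectors of $P$. Let $P_0\subset P$ be the submodule which these vectors generate.

Then $\operatorname{gr}P_0$ contains the image of $IS$, so $\operatorname{gr}(P/P_0)$ is a quotient of $J/IS$. By (2.1.1), $H_{P/P_0}=O((1-q)^h)H_S$. By (2.2.1) this forces $P=P_0$. $\square$

**Corollary.** *For such $V$, the category of discrete $U(V)$-modules is locally Noetherian. Every finitely generated module, in particular every simple one, is finitely presented in this category.* $\square$

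*Remark.* By [K], Proposition 2.3, the homotopy category of complexes of injective discrete modules is then compactly generated. Its compact objects form the bounded derived category of finitely generated modules.

**2.3. Codimension and multiplicity.** Keep $V$, $M$, $S$ and $C_1$ as in 2.2.

**Proposition.** *For every non-zero subquotient $Q$ of $M$ there are integers $0\le c(Q)\le C_1$ and $m(Q)\ge1$ such that*
$$H_Q(q)/H_S(q)\sim m(Q)\,(1-s)^{c(Q)}\quad\text{as }q\to1.$$
*The Krull dimension of $Q$, in the sense of Gabriel and Rentschler, is at most $\lfloor C_1\rfloor-c(Q)$. In particular, every finitely generated module has finite Krull dimension.*

*Proof.* One has $\operatorname{gr}Q=J'/J$ for homogeneous ideals $J\subset J'$ of $S$. Apply (2.1.1) to both, with $h>C_1$. We get $H_Q/H_S=f(s)+O((1-s)^h)$ with $f\in\mathbb Z[s]$. By (2.2.1), $f$ vanishes at $s=1$ to order at most $C_1$. Its leading coefficient in powers of $1-s$ is an integer, and it is positive because $H_Q>0$. This proves the first assertion.

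Hilbert series are additive along chains of submodules. So in a descending chain of submodules of $Q$, at most $m(Q)$ factors have codimension $c(Q)$, and every other non-zero factor has larger codimension. The bound follows by descending induction on $c(Q)$. $\square$

**2.4. On the hypotheses.** (i) Simplicity cannot be omitted, even when $V$ has a conformal vector. Take the semidirect product of the Virasoro algebra and an abelian ideal with basis $x_n$, where $[L_m,x_n]=-nx_{m+n}$. Fix the central charge. The vacuum module is a freely generated vertex algebra. For $j\ge0$, let $M_j$ be induced from the zero character of the span of the $L_n$, $n\ge0$, and the $x_n$, $n\ge-j$. By the PBW theorem, $M_0\to M_1\to\cdots$ is an infinite sequence of proper surjections of discrete modules. So $M_0$ is not Noetherian.

(ii) Theorem 1.3 does not require free generation, but the proof of Theorem 2.2 does. I do not know whether Theorem 2.2 holds for all simple, strongly finitely generated $V$, or for superalgebras. The analog of (2.1.1) fails when infinitely many variables have square zero. Killing one of them divides the Hilbert series by about $2$, instead of multiplying it by a factor of order $1-q$.

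## 3. Applications.

**3.1. Virasoro, affine and W-algebras.** Let $k=\mathbb C$, and let $\mathfrak g$ be a simple Lie algebra with dual Coxeter number $h^\vee$ and lacing number $r^\vee$. We use the following known facts.

(a) The universal Virasoro vertex algebra is simple unless its central charge is $1-6(m-n)^2/mn$ for coprime integers $m,n\ge2$; see [GK].

(b) The universal affine vertex algebra $V^\kappa(\mathfrak g)$ is simple unless $r^\vee(\kappa+h^\vee)$ is a non-negative rational number which is not the reciprocal of an integer [GK].

(c) For any nilpotent $f\in\mathfrak g$, the universal W-algebra $W^\kappa(\mathfrak g,f)$ is freely generated by $\dim\mathfrak g^f$ even fields with weights in $1+\frac12\mathbb Z_{\ge0}$ [KW]. It is simple for all $\kappa$ outside a countable set ([CL], §3).

The algebras in (a) and (b) are freely generated by the PBW theorem. Their modules are the smooth modules over the corresponding Lie algebras, that is, those in which each vector is killed by all sufficiently high modes. So Section 2 gives:

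**Corollary.** *Finitely generated smooth modules are Noetherian, of finite Krull dimension, over the Virasoro algebra and over $\hat{\mathfrak g}$, at every central charge or level not excluded in (a), (b). The same holds for finitely generated weak modules over $W^\kappa(\mathfrak g,f)$ whenever this vertex algebra is simple.* $\square$

For instance, at these parameters all submodules of Verma modules and of Whittaker modules are finitely generated, whatever the weight or the character.

**3.2. The gauge algebroid.** Let $k$ again be any field of characteristic $0$. Let $G$ be any linear algebraic group over $k$, with Lie algebra $\mathfrak g$. The connections $d+\omega$, $\omega\in\mathfrak g((t))dt$, form an ind-scheme. Its topological algebra of functions is $R=\operatorname{Sym}^!(\mathfrak g^*((t)))$, where $\varphi\in\mathfrak g^*((t))$ is the function $\omega\mapsto\operatorname{Res}\langle\varphi,\omega\rangle$.

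The Lie algebra $L=\mathfrak g((t))$ acts on $R$ by infinitesimal gauge transformations. Let $U^{ch}_R(L_R)^\flat$ be the chiral enveloping algebra of the rigidified extension from [B] 2.7.

By its description in [B] 2.10(a), a discrete module over this algebra is a smooth module over the Lie algebra $L\oplus\mathfrak g^*((t))\oplus k$ on which $1\in k$ acts as the identity. Writing $x_m=xt^m$ and $\varphi_n=\varphi t^n$, the brackets are
$$[x_m,y_n]=[x,y]_{m+n},\qquad[\varphi_m,\psi_n]=0,\qquad[x_m,\varphi_n]=(\operatorname{ad}^*_x\varphi)_{m+n}+m\langle\varphi,x\rangle\delta_{m+n,0}.$$
This is the affine Lie algebra of $\mathfrak g\ltimes\mathfrak g^*$ with its hyperbolic form. So these modules are the modules over its vacuum vertex algebra $V_G$, which is freely generated in weight $1$.

For $r\ge0$ let $R_r:=k[\varphi_n:n<r]$, with $\varphi$ running over a basis of $\mathfrak g^*$. This is the ring of functions on the scheme $X_r$ of connections with pole of order at most $r$. One has $V_G=U(L)\otimes_{U(\mathfrak g[[t]])}R_0$.

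**Lemma.** *The vertex algebra $V_G$ is simple.*

*Proof.* Filter $V_G$ by the PBW degree in $U(L)$. The associated graded is the polynomial ring over $R_0$ in the $x_{-m}$, $m\ge1$. For $n\ge1$ the operator $\varphi_n$ lowers the filtration by one and induces an $R_0$-linear derivation. This derivation kills $x_{-m}$ for $m<n$, and sends $x_{-n}$ to $n\langle\varphi,x\rangle$.

Take a vector of positive filtration degree, and let $n$ be the largest index for which some $x_{-n}$ occurs in its symbol. On this symbol the $\varphi_n$ act as $n$ times the partial derivatives in the variables $x_{-n}$. So one of them produces a non-zero vector of smaller degree. Hence every non-zero submodule contains a non-zero element of $R_0$.

On $R_0$ the derivation $x_n$, $n\ge1$, kills $\varphi_{-m}$ for $m<n$, and sends $\varphi_{-n}$ to $n\langle\varphi,x\rangle$. The same argument lowers the degree of any non-constant polynomial without killing it. So the submodule contains $\mathbf 1$. $\square$

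**Corollary.** *Finitely generated discrete $U^{ch}_R(L_R)^\flat$-modules are Noetherian.* $\square$

**3.3. $\mathcal O$-modules on the stack of formal connections.** Let $K$ be $G[[t]]$ or one of its congruence subgroups. It acts on $X_r$ by gauge transformations.

Raskin [R] observed that $X_r/G[[t]]$ need not be locally of finite type, already for $r=1$ and $G=\mathbb G_m\ltimes\mathbb G_a$. The reason is that resonances occur at arbitrarily high order. He proved that the quotient by a suitable congruence subgroup becomes an Artin stack of finite type once a long enough initial segment of the connection is fixed. The next theorem gives finiteness over all of $X_r$ at once.

**Theorem.** *Let $N$ be a $K$-equivariant $R_r$-module which is finitely generated over $R_r$. Then every $K$-stable submodule of $N$ is finitely generated over $R_r$. In particular, every $K$-invariant ideal of $R_r$ is finitely generated, and the abelian category of quasi-coherent sheaves on $X_r/K$ is locally Noetherian.*

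*Proof.* Let $\mathfrak k$ be the Lie algebra of $K$. The module $N$ is a union of finite-dimensional $K$-modules, and each of these factors through a quotient of $K$ of finite type. Also, the $\varphi_n$ with $n\ge r$ act on $N$ by zero. So $N$ is a smooth module over the open subalgebra $\mathfrak k\oplus\mathfrak g^*((t))\oplus k$ of the Lie algebra in 3.2.

The induced module $U(L)\otimes_{U(\mathfrak k)}N$ is smooth and finitely generated, hence Noetherian by Corollary 3.2. By the PBW theorem, induction preserves strict inclusions. Therefore the $K$-stable $R_r$-submodules of $N$ satisfy the ascending chain condition.

Such a submodule $N'$ is the directed union of the $R_rW$, where $W$ runs over its finite-dimensional $K$-stable subspaces. So $N'=R_rW$ for one $W$, and $N'$ is finitely generated. Every equivariant module is likewise the union of its submodules $R_rW$, which gives the last assertion. $\square$
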